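\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\title{A sharp volume bound for geometric flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sign}{sign}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tM}{\widetilde M}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
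\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
Let $M^n$, $n\geq3$, be a closed manifold with a map of degree $d\neq0$ to a
closed hyperbolic manifold $N$. Let $g(t)$ solve $\partial_tg=-2\sS$ and
satisfy M\"uller's condition $\sD\geq0$. We show that if the flow exists for
all time and starts with $\tr\sS\geq-n(n-1)$, then
$\Vol(M,g(0))\geq|d|\Vol(N)$. This yields the optimal lower bound for the
forwards reduced volume. For the Ricci flow, it proves Schoen's conjecture on
hyperbolic volume for every metric whose flow is immortal, in all dimensions
and without assumptions on curvature, diameter or collapsing along the flow.
Near equality forces the Ricci flow to converge smoothly to a hyperbolic
metric. As a consequence, on a closed hyperbolic four-manifold every immortal
Ricci flow with scalar curvature $O(1/t)$ converges, after rescaling, to a
hyperbolic metric.
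\end{abstract}

\section{Introduction and formulation of the main results}\label{S1}

Throughout, $M$ is a closed, connected, oriented manifold of dimension
$n\geq3$. We consider smooth families of metrics $g(t)$ on $M$, starting at
$t=0$, and write
\begin{equation}\label{1.flow}
\partial_tg=-2\sS,\qquad S=\tr_g\sS .
\end{equation}
The Ricci flow is the case $\sS=\Ric$. We work in the following class of flows,
which is due to M\"uller \cite{Mu}. See \cite{FH} for its interpretation as a
parabolic curvature bound.

\begin{definition}[admissible flows]\label{1.def}
Set
\[
D_0=\partial_tS-\Delta S-2|\sS|^2,\qquad B=2\Div\sS-dS,\qquad E=\Ric-\sS .
\]
The flow is \emph{admissible} if
$\sD(\sS,X):=D_0+2B(X)+2E(X,X)\geq0$ for all tangent vectors $X$ at all times.
It is \emph{immortal} if it is defined for all $t\geq0$.
\end{definition}

For an admissible flow the maximum principle gives $S\geq-\frac n{2t}$, so
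$t^{-n/2}\Vol(M,g(t))$ does not increase. If the flow is immortal, we denote
the limit by $V_\infty$. M\"uller proved that the forwards reduced volume
\[
V_f(t)=\int_M(4\pi t)^{-n/2}e^{\ell_f}\,dV,\qquad
\ell_f(y,t)=\inf_\gamma\frac1{2\sqrt t}\int_0^t\sqrt{t'}
\big(S+|\dot\gamma|^2\big)\,dt',
\]
does not increase either. Here $\gamma$ runs from a fixed base point to $y$.

For the Ricci flow, $V_f$ was introduced by Feldman, Ilmanen and Ni \cite{FIN}
in order to detect the Einstein part of a long-time solution. They conjectured
that $V_\infty$ is the volume of a negative Einstein limit of $g(t)/t$.
Non-collapsed limits are indeed singular Einstein spaces \cite{Ba3}, and other
limits have been studied under curvature and diameter bounds \cite{Lo,Hu}.
These results do not say how large $V_\infty$ is. In dimension three,
Perelman's work shows that it is determined by the hyperbolic pieces of $M$;
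see \cite{Pe2,KL,Ba1}. Our aim is to prove the corresponding sharp lower bound
in every dimension. We assume:
\begin{quote}
(H)\quad $(N,h)$ is a closed oriented $n$-manifold of curvature $-1$, and
$\varphi:M\to N$ is a continuous map of degree $d\neq0$.
\end{quote}

\begin{theorem}[sharp volume bound]\label{1.main}
For every $\eps>0$ there is $T=T(n,\eps)<\infty$ with the following property.
If \textup{(H)} holds and $g(t)$, $t\in[0,T]$, is an admissible flow with
$S\geq-n(n-1)$ at $t=0$, then
\[
\Vol(M,g(0))\geq(1-\eps)\,|d|\Vol(N,h).
\]
\end{theorem}

\begin{corollary}\label{1.cor}
Assume \textup{(H)} and let $g(t)$ be an immortal admissible flow.
\begin{enumerate}
\item[(a)] If $S\geq-n(n-1)$ at $t=0$, then $\Vol(M,g(0))\geq|d|\Vol(N,h)$.
\item[(b)] For all $t>0$,
\[
\frac{\Vol(M,g(t))}{t^{n/2}}\geq\big(2(n-1)\big)^{n/2}|d|\Vol(N,h),\qquad
V_f(t)\geq\Big(\frac{n-1}{2\pi e}\Big)^{n/2}|d|\Vol(N,h).
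\]
\end{enumerate}
All three constants are optimal.
\end{corollary}

Schoen \cite{Sc} conjectured that $R\geq-n(n-1)$ implies
$\Vol(N,g)\geq\Vol(N,h)$ for every metric $g$ on $N$. This is known for $n=3$
by Perelman's work. Besson, Courtois and Gallot proved it for $g$ close to $h$
\cite{BCG1}, and under the stronger hypothesis $\Ric\geq-(n-1)g$ \cite{BCG2}.
Macroscopic versions with non-sharp constants appear in \cite{Gu,BK}. We know
of no proof for $n\geq4$. Corollary \ref{1.cor} proves the conjecture for all
metrics whose Ricci flow is immortal, and it contains the inequality under the
Ricci bound as a special case.

For the Ricci flow, the bound is rigid.

\begin{theorem}[convergence near equality]\label{1.rigid}
Given $(N,h)$ and $d$, there are $\eps>0$ and $T<\infty$ with the following
property. Assume \textup{(H)}, and let $g(t)$, $t\in[0,T]$, be a Ricci flow on
$M$ whose initial metric satisfies
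\[
R\geq-n(n-1),\qquad\Vol(M,g(0))\leq(1+\eps)|d|\Vol(N,h).
\]
Then the flow extends to all $t\geq0$, the metrics $g(t)/t$ converge smoothly
to a metric of constant negative curvature, and $\varphi$ is homotopic to a
covering map.
\end{theorem}

In dimension four the Gauss--Bonnet formula supplies a matching upper bound.
We write $\|M\|$ for the simplicial volume.

\begin{theorem}[dimension four]\label{1.four}
Let $g(t)$ be an immortal Ricci flow on $M^4$ with $R\leq C/t$. Then
\[
2\chi(M)-3|\sign(M)|\geq\frac{\|M\|}{144\pi^2}.
\]
If \textup{(H)} holds, then also $2\chi(M)-3|\sign(M)|\geq2|d|\chi(N)$, and
equality implies the conclusions of Theorem \ref{1.rigid}. In particular, if
$M$ is homotopy equivalent to $N$, then $M$ is diffeomorphic to $N$ and
$g(t)/t$ converges smoothly to a metric of constant negative curvature.
\end{theorem}

The last statement extends the uniqueness of Einstein metrics on hyperbolic
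four-manifolds \cite{BCG2} to the Ricci flow, with arbitrary initial metric. An
inequality like the first one was conjectured for non-singular solutions by
Fang, Zhang and Zhang \cite{FZZ}.

\medskip\noindent\emph{Remark.} We do not prove Schoen's conjecture in full.
Theorem \ref{1.main} says that a counterexample must become singular under
every admissible flow, within a time that depends only on $n$ and on its
relative volume deficit. We have also not removed the bound $R\leq C/t$ from
Theorem \ref{1.four}.

\medskip
The proof uses the barycenter map of \cite{BCG2}. There the map is controlled
by the volume entropy, which a scalar curvature bound does not control
\cite{KSX}. We build it instead from the heat flow on the universal cover. The
known gradient estimates bound its energy with a constant proportional to $n$,
whereas the sharp result needs $n-1$. The main new step is to gain this one
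dimension, by an integral form of Yau's estimate for positive harmonic
functions \cite{Ya,LiW} that holds on an evolving manifold without curvature
bounds. Integral formulas play a similar role for a fixed metric in \cite{LeW}.

Section \ref{S2} contains examples. In Section \ref{S3} we construct the heat
flow and the barycenter map, and in Section \ref{S4} we prove the gradient
estimate. Theorem \ref{1.main} is proved in Section \ref{S5}, and the other two
theorems in Section \ref{S6}.

\section{Some examples}\label{S2}

\paragraph{i) Expanding a fixed metric.}
Let $g(t)=(1+2(n-1)t)g_0$. Then $D_0=0$, $B=0$ and $E=\Ric(g_0)+(n-1)g_0$, so
the flow is admissible exactly when $\Ric(g_0)\geq-(n-1)g_0$. In this case
Corollary \ref{1.cor}(a) is the inequality of \cite{BCG2}.

If $\varphi$ is a Riemannian covering, this flow is a Ricci flow and (a) is an
equality. Both inequalities in (b) become equalities as $t\to\infty$. For the
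second one, curves that come to rest at time $1$ show that $\ell_f\to-n/2$
uniformly. Hence the constants are optimal.

\paragraph{ii) The Ricci flow.}
Here $\sD\equiv0$. Along an immortal Ricci flow, Perelman's invariant
$\bar\lambda=\lambda\Vol^{2/n}$ increases to $-\frac n2V_\infty^{2/n}$
\cite[Section 1]{FIN}. So under (H), the initial metric of such a flow satisfies
\[
\bar\lambda(g(0))\leq-n(n-1)\big(|d|\Vol(N,h)\big)^{2/n}.
\]
By Theorem \ref{1.four}, if $n=4$ then neither $N\#\mathbb{CP}^2$ nor
$N\#(S^1\times S^3)$ carries an immortal Ricci flow with $R\leq C/t$. The same
holds for any exotic smooth structure on $N$.

\paragraph{iii) List's flow and the harmonic Ricci flow.}
These have $\sS=\Ric-\alpha\,d\phi\otimes d\phi$, where $\phi$ solves the
harmonic map heat flow. They are admissible when $\alpha(t)\geq0$ is
non-increasing \cite{Mu}. Corollary \ref{1.cor}(a) therefore applies to
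immortal solutions with $R-\alpha|d\phi|^2\geq-n(n-1)$ at $t=0$.

\paragraph{iv) The Lorentzian mean curvature flow.}
For closed spacelike hypersurfaces in a spacetime satisfying the sectional
curvature condition of \cite[Section 2]{Mu}, the mean curvature flow is
admissible, and $S=-H^2$. If it is immortal and (H) holds, then scaling gives
$\max|H|^n\Vol(M)\geq(n(n-1))^{n/2}|d|\Vol(N,h)$ on every slice.

\section{The heat flow and the barycenter map}\label{S3}

Let $g(t)$ be admissible. Since the polynomial
$\lambda\mapsto\sD(\sS,\lambda X)$ is nonnegative,
\begin{equation}\label{3.disc}
D_0\geq0,\qquad E\geq0,\qquad B(X)^2\leq2D_0\,E(X,X).
\end{equation}
The letter $C$ denotes constants depending only on $n$, unless other
dependences are indicated.

\paragraph{Rescaling.}
Put $s=\log t$, $g_s=e^{-s}g(e^s)$ and $V(s)=\Vol(M,g_s)$. Whenever the time
variable is $s$, all norms, traces and derivatives refer to $g_s$, and
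$S,B,D_0$ are multiplied by $t,t,t^2$ respectively. This preserves
\eqref{3.disc}. Set $\Box=\partial_s-\Delta$, $\sT=\sS+\frac12g$ and
$\sigma=\tr\sT=S+\frac n2\geq0$. Then
\begin{equation}\label{3.resc}
\partial_sg=-2\sT,\qquad\partial_s\,dV=-\sigma\,dV,\qquad
\Box\sigma=2|\sT|^2+D_0-\sigma .
\end{equation}

\paragraph{A caloric partition of unity.}
Let $\Gamma$ be the deck group of the universal cover $\tM$. Choose a smooth
function $\rho$ on $\tM$ that differs by a bounded amount from the
$g(0)$-distance to a point, and whose derivatives of positive order are all
bounded. If $\Lambda$ exceeds the exponential growth rate of $\tM$, then
\[
k_0=e^{-\Lambda\rho}\Big/\sum_{\gamma\in\Gamma}e^{-\Lambda\rho\circ\gamma}
\]
is well defined. Let $k$ be the bounded solution of $\partial_tk=\Delta_{g(t)}k$
on $\tM$ with initial value $k_0$. Put $k_\gamma=k\circ\gamma$ and $w=\log k$.

The quotient $k/k_0$ solves a linear parabolic equation with initial value $1$,
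and the coefficients are bounded together with all their derivatives. Hence, on
compact time intervals, $k/k_0$ is bounded above and below by positive
constants, and all derivatives of $w$ of positive order are bounded. These
qualitative bounds justify the termwise differentiations, integrations by parts
and maximum principles used below. By uniqueness for the heat equation on $M$,
we have $\sum_\gamma k_\gamma\equiv1$.

For a function $\psi$ on $\tM$, define its average
$[\psi]=\sum_\gamma(\psi k)\circ\gamma$, which is a function on $M$. We set
\[
Q=|\D w|^2,\qquad
\sI=\sum_\gamma\frac{dk_\gamma\otimes dk_\gamma}{k_\gamma},\qquad
I=\tr\sI=[Q].
\]
Thus $\sI$ is the Fisher metric of the probability vectors
$(k_\gamma(x))_{\gamma\in\Gamma}$. The next lemma is a variant of known
gradient estimates \cite{Ha1,Zh,HN,Ba2}.

\begin{lemma}\label{3.point}
With respect to $g_s$ we have $\sI\leq\frac12g$ and $[Q^p]\leq C(n,p)$ for all
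$p\geq1$.
\end{lemma}

\begin{proof}
We use the time $t$. Since $E\geq0$, Bochner's formula shows that
$2t|\D v|^2+v^2$ is a subsolution of the heat equation whenever $v$ is a
solution. If $v>0$, the same is true of $t|\D v|^2/v+v\log v$.

Let $v=\sum a_\gamma k_\gamma$ with bounded coefficients $a_\gamma$. Jensen's
inequality at $t=0$ and the maximum principle give
$2t|\D v|^2\leq\sum a_\gamma^2k_\gamma$. Fix $(x,t)$ and a unit vector $e$ at
$x$, and take $a_\gamma=\partial_e\log k_\gamma(x,t)$. This yields
$2t\,\sI(e,e)^2\leq\sI(e,e)$, which is the first claim.

Next let $\lambda>0$, and let $v$ be the sum of those $k_\gamma$ for which
$\partial_e\log k_\gamma(x,t)\geq\lambda$, if there are any. Then $0<v\leq1$,
so the maximum principle gives $t|\D v|^2\leq v^2\log(1/v)$. At $(x,t)$ we have
$\lambda v\leq|\D v|$, and hence $v(x,t)\leq e^{-t\lambda^2}$. Applying this
tail bound to the vectors $\pm e_i$ of an orthonormal basis bounds all moments
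of $tQ$.
\end{proof}

\paragraph{The barycenter map.}
Assume (H). The metric $\bar h=2(n-1)h$ has $\Ric=-\frac12\bar h$ and sectional
curvature $-\kappa^2$, where $\kappa^{-2}=2(n-1)$. We abbreviate
\[
Q_0=\frac{n-1}2,\qquad V_N=|d|\Vol(N,\bar h).
\]
The following construction is that of \cite{BCG2}, with the weights $k_\gamma$
in place of exponentials of the distance.

\begin{lemma}\label{3.bary}
For each $s$ there is a smooth map $F:(M,g_s)\to(N,\bar h)$ homotopic to
$\varphi$, and a smooth field $H$ of positive symmetric endomorphisms of
$F^*TN$ with $\tr H=1$, such that $J=|\det dF|$ has the following properties.
\begin{enumerate}
\item[(a)] $J\leq(I/Q_0)^{n/2}$.
\item[(b)] For each $\eta>0$ there is $\eta'=\eta'(n,\eta)>0$ such that, at any
point, $|J-1|+|I-Q_0|\leq\eta'$ implies
$|H-\frac1n\mathrm{Id}|+|F^*\bar h-g|\leq\eta$.
\item[(c)] Wherever $H\leq\frac12$, we have $|dF|+|\D H|\leq C$ and
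$|\D dF|\leq C\big(1+[\,|\D^2w|\,]\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $o\in\widetilde N$. Let $\theta_\gamma$ be the visual probability measure
of the point $\varphi_*(\gamma)^{-1}o$ on the sphere at infinity, and put
$m_x=\sum_\gamma k_\gamma(x)\theta_\gamma$. This is an equivariant family of
probability measures with full support and no atoms.

Let $b_\xi$ be the Busemann function of $\xi$, normalized by $b_\xi(o)=0$. It
satisfies $\D^2b_\xi=\kappa(\bar h-db_\xi\otimes db_\xi)$. The function
$\int b_\xi\,dm_x(\xi)$ is proper and has positive definite Hessian. Its unique
minimum point $F(x)$ is therefore a smooth equivariant function of $x$. As
$\widetilde N$ is contractible, the induced map $M\to N$ is homotopic to
$\varphi$.

Set $H=\int db_\xi\otimes db_\xi\,dm_x$, evaluated at $F(x)$. Differentiating
the identity $\int db_\xi(F(x))\,dm_x=0$ gives
\begin{equation}\label{3.dF}
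\kappa\big\langle(1-H)\,dF(v),z\big\rangle
=-\sum_\gamma dk_\gamma(v)\int db_\xi(z)\,d\theta_\gamma .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{3.CS}
\kappa\big|\big\langle(1-H)\,dF(v),z\big\rangle\big|
\leq\sI(v,v)^{1/2}H(z,z)^{1/2},
\end{equation}
and therefore
\[
J\leq\kappa^{-n}\frac{\sqrt{\det H}}{\det(1-H)}\sqrt{\det\sI}.
\]
By \cite[Appendix B]{BCG2}, for $n\geq3$ the quotient on the right is at most
$n^{n/2}(n-1)^{-n}$, and it approaches this value only if
$H\to\frac1n\mathrm{Id}$. Together with $\det\sI\leq(I/n)^n$, this proves (a).

If $J\to1$ and $I\to Q_0$, both of these inequalities approach equality. Thus
$H\to\frac1n\mathrm{Id}$ and $\sI\to\frac{Q_0}ng$. Now \eqref{3.CS} bounds the
operator norm of $dF$ by $1+o(1)$. Since $J\to1$, all singular values of $dF$
tend to $1$. This is (b).

For (c), the bound on $dF$ follows from \eqref{3.CS} and Lemma \ref{3.point}.
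The other two bounds follow by differentiating the definition of $H$ and
\eqref{3.dF}. Here one uses that $db_\xi$ and $\D^2b_\xi$ are bounded, that
$\sum|\D k_\gamma|\leq\sqrt I$, and that
$\sum|\D^2k_\gamma|\leq[\,|\D^2w|\,]+I$.
\end{proof}

Since $F$ has degree $d$, we obtain for every $s$
\begin{equation}\label{3.deg}
V_N\leq\int_MJ\,dV\leq\int_M(I/Q_0)^{n/2}\,dV .
\end{equation}
The bound $I\leq n/2$ of Lemma \ref{3.point} already gives
\begin{equation}\label{3.half}
V(s)\geq\Big(\frac{n-1}n\Big)^{n/2}V_N\geq\tfrac12V_N .
\end{equation}

\section{A sharp gradient estimate}\label{S4}

In this section we consider a sequence of admissible flows on closed
$n$-manifolds, together with intervals $[a,b]$ of rescaled time on which they
are defined, such that
\begin{equation}\label{4.hyp}
b-a\to\infty,\qquad\delta:=\frac{V(a)}{V(b)}-1\to0 .
\end{equation}
The index of the sequence is suppressed, and all limits refer to it.

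\paragraph{The flow is almost static.}
As in \cite{FIN}, let $u=e^{-f}$ solve the conjugate heat equation
$-\partial_su=\Delta u-\sigma u$ on $M\times[a,b]$, with $u(\cdot,b)=1$. Then
$0<u\leq1$ because $\sigma\geq0$, and $\int u\,dV=V(b)$. Hence
\begin{equation}\label{4.u}
\int_M(1-u)\,dV\leq\delta V(b)\qquad\text{for all }s\in[a,b].
\end{equation}
The derivative of $\int u\log u\,dV$ is $\int(|\D f|^2+\sigma)u\,dV$. Since
$u\log u\geq u-1$, it follows that
\begin{equation}\label{4.f}
\int_a^b\!\!\int_M\big(|\D f|^2+\sigma\big)u\,dV\,ds\leq\delta V(b).
\end{equation}
Choose $b'\in[b-1,b]$ with $\int\sigma u\,dV\leq\delta V(b)$ at time $b'$.
Multiplying the last equation of \eqref{3.resc} by $u$ and integrating, we get
\begin{equation}\label{4.T}
\int_a^{b'}\!\!\int_M\big(2|\sT|^2+D_0\big)u\,dV\,ds\leq2\delta V(b).
\end{equation}

\paragraph{An expectation.}
For functions $\psi$ on $\tM\times[a,b]$ that are bounded together with their
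derivatives, set
\[
\EE_s\psi=\frac1{V(b)}\int_{\tM}\psi\,k\,u\,dV
=\frac1{V(b)}\int_M[\psi]\,u\,dV .
\]
This is integration against a probability measure. Let
\[
q=\partial_sw=\Delta w+Q,\qquad\sP=\Box-2\langle\D w,\D\,\cdot\,\rangle .
\]
From $\Box(\psi k)=k\sP\psi$ and $qk=\Delta k$ we obtain the two identities
\begin{align}
\frac d{ds}\EE_s\psi&=\EE_s\sP\psi,\label{4.time}\\
\EE_s(\psi q)&=-\EE_s\langle\D\psi,\D w\rangle
+\EE_s\big(\psi\langle\D f,\D w\rangle\big).\label{4.space}
\end{align}
Bochner's formula, and the formula
$\partial_s\Delta=2\langle\sT,\D^2\,\cdot\,\rangle+B(\D\,\cdot\,)$ for the
variation of the Laplacian, give
\begin{align}
\sP Q&=-2|\D^2w|^2-2E(\D w,\D w)+Q,\label{4.Q}\\
\sP q&=2\big\langle\sT,\D^2w+dw\otimes dw\big\rangle+B(\D w).\label{4.q}
\end{align}
Since $0\leq\EE_sQ\leq n/2$, equations \eqref{4.time} and \eqref{4.Q} imply
\begin{equation}\label{4.hess}
\int_{s_1}^{s_2}\EE_s\big(|\D^2w|^2+E(\D w,\D w)\big)\,ds
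\leq\frac n4(1+s_2-s_1)
\end{equation}
whenever $a\leq s_1\leq s_2\leq b$. In particular, we can choose
$a'\in[a,a+1]$ with $\EE_{a'}|q|\leq C$.

Let $\EE$ be the average of $\EE_s$ over $s\in[a',b']$. By \eqref{4.f},
\eqref{4.T}, \eqref{4.hess} and Lemma \ref{3.point},
\begin{equation}\label{4.sum}
\begin{gathered}
\EE\big(|\D f|^2+|\sT|^2+D_0\big)\to0,\\
\EE\big(|\D^2w|^2+E(\D w,\D w)+q^2+Q^p\big)\leq C(n,p).
\end{gathered}
\end{equation}

If $w$ is a multiple of a Busemann function on hyperbolic space and $e^w$ is
harmonic, then $\D^2w=-P$, where
\[
P=\frac{Qg-dw\otimes dw}{n-1}.
\]
We use this tensor as a comparison in general.

\begin{proposition}\label{4.prop}
Under \eqref{4.hyp} we have $\EE(Q-Q_0)_+\to0$. If in addition $\EE Q\to Q_0$,
then $\EE|\D^2w+P|^2\to0$.
\end{proposition}

\begin{proof}
We first show that $k$ is almost harmonic. This is a differential version of
the zero--two law for Markov semigroups.

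\medskip\noindent\textbf{Claim 1:} $\EE(Q|q|)\to0$.

\smallskip\noindent
By \eqref{4.q}, \eqref{3.disc}, \eqref{4.sum} and the Cauchy--Schwarz
inequality,
\[
\EE|\sP q|\leq C\big(\EE|\sT|^2\big)^{1/2}+C\big(\EE D_0\big)^{1/2}\to0 .
\]
Let $\beta(q)=\sqrt{1+q^2}$, so that $|\beta'|\leq1$ and $0<\beta''\leq1$. We
have $\sP\beta(q)=\beta'\sP q-\beta''|\D q|^2$. Hence \eqref{4.time} and the
choice of $a'$ give
\[
\EE\big(\beta''|\D q|^2\big)
\leq\EE|\sP q|+\frac{\EE_{a'}\beta(q)}{b'-a'}\to0 .
\]
Now apply \eqref{4.space} with $\psi=\beta'(q)$:
\[
\EE\frac{q^2}{\sqrt{1+q^2}}
\leq\Big(\big(\EE\,\beta''|\D q|^2\big)^{1/2}
+\big(\EE|\D f|^2\big)^{1/2}\Big)(\EE Q)^{1/2}\to0 .
\]
So $q\to0$ in probability. As $q$ is bounded in $L^2$, it tends to $0$ in
$L^{3/2}$. As $Q$ is bounded in $L^3$, the claim follows.

\medskip\noindent\textbf{Claim 2:} Let $\Psi$ be smooth and convex on
$[0,\infty)$, with $\Psi(0)=0$ and $0\leq\Psi'\leq1$. Then
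\begin{equation}\label{4.yau}
\limsup\,\EE\Big(\Psi'(Q)\big((n-1)|\D^2w+P|^2+Q(Q-Q_0)\big)\Big)\leq0 .
\end{equation}

\smallskip\noindent
We have $|P|^2=Q^2/(n-1)$, $\Delta w=q-Q$ and
$2\D^2w(\D w,\D w)=\langle\D w,\D Q\rangle$. Expanding the square therefore
gives
\[
(n-1)|\D^2w|^2=(n-1)|\D^2w+P|^2+Q^2+\langle\D w,\D Q\rangle-2Qq .
\]
Insert this into \eqref{4.Q}, and use $E\geq0$ and
$\sP\Psi(Q)\leq\Psi'(Q)\sP Q$. We obtain
\begin{multline*}
\Psi'(Q)\big((n-1)|\D^2w+P|^2+Q(Q-Q_0)\big)\\
\leq-Q_0\,\sP\Psi(Q)-\langle\D w,\D\Psi(Q)\rangle+2\Psi'(Q)Qq .
\end{multline*}
Each term on the right has expectation tending to zero. For the first term this
follows from \eqref{4.time}, because $0\leq\EE_s\Psi(Q)\leq n/2$ and
$b'-a'\to\infty$. For the third it is Claim 1. For the second, \eqref{4.space}
gives
\[
\big|\EE\langle\D w,\D\Psi(Q)\rangle\big|
\leq\EE(Q|q|)+\big(\EE|\D f|^2\big)^{1/2}\big(\EE Q^3\big)^{1/2}\to0 .
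\]
This proves Claim 2.

\medskip
Now choose $\Psi$ with $\Psi=0$ on $[0,Q_0]$ and $\Psi'>0$ on $(Q_0,\infty)$.
The integrand in \eqref{4.yau} is then nonnegative, so $(Q-Q_0)_+\to0$ in
probability. By \eqref{4.sum} it also tends to $0$ in $L^1$.

If moreover $\EE Q\to Q_0$, then $\EE|Q-Q_0|\to0$. The moment bounds then give
$\EE\big(Q(Q-Q_0)\big)\to0$, and the last assertion is \eqref{4.yau} with
$\Psi(Q)=Q$.
\end{proof}

\section{Proof of Theorem \ref{1.main}}\label{S5}

We first combine the two previous sections. Suppose that \eqref{4.hyp} holds
and that each manifold in the sequence satisfies (H), where $N$ and $d$ may
vary. Since $I\leq n/2$, we have
\begin{equation}\label{5.pt}
J\leq(I/Q_0)^{n/2}\leq1+C(I-Q_0)_+ .
\end{equation}
Jensen's inequality gives $(I-Q_0)_+\leq[(Q-Q_0)_+]$. Using \eqref{4.u} and
Proposition \ref{4.prop}, we find
\begin{equation}\label{5.avg}
\frac1{(b'-a')V(b)}\int_{a'}^{b'}\!\!\int_M(I-Q_0)_+\,dV\,ds
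\leq\EE(Q-Q_0)_++C\delta\to0 .
\end{equation}
Averaging \eqref{3.deg} over $[a',b']$ therefore yields
\begin{equation}\label{5.key}
V_N\leq(1+o(1))\,V(b).
\end{equation}

\begin{proof}[Proof of Theorem \ref{1.main}]
Suppose the theorem fails for some $\eps\in(0,1)$. Then there is a sequence of
counterexamples defined on intervals $[0,T]$ with $T\to\infty$. Since
$\partial_tS-\Delta S\geq\frac2nS^2$, the maximum principle gives
$S\geq-n(n-1)/(1+2(n-1)t)$. Consequently
\begin{equation}\label{5.up}
V(s)\leq\big(2(n-1)+e^{-s}\big)^{n/2}\Vol(M,g(0)).
\end{equation}
Together with \eqref{3.half}, this shows that for large $T$
\[
\tfrac12\leq\frac{V(s)}{V_N}\leq1-\frac\eps2
\qquad\text{for }s\in[\tfrac12\log T,\log T].
\]
Divide this interval into $m=\lfloor\sqrt{\log T}\rfloor$ equal parts. As $V$
is non-increasing, one part $[a,b]$ satisfies $1\leq V(a)/V(b)\leq2^{1/m}$.
Thus \eqref{4.hyp} holds, and \eqref{5.key} contradicts
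$V(b)\leq(1-\eps/2)V_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{1.cor}]
Part (a) follows by letting $\eps\to0$. For (b), fix $t>0$ and put
$\lambda=2(n-1)t$. The restarted flow
\begin{equation}\label{5.restart}
t'\longmapsto\lambda^{-1}g(t+\lambda t')
\end{equation}
is admissible, and it has $S\geq-n(n-1)$ at $t'=0$. Applying (a) to it gives
the first inequality. The bound $S\geq-\frac n{2t}$ implies $\ell_f\geq-n/2$,
as observed in \cite{FIN}, and the second inequality follows. Optimality was
shown in Section \ref{S2}.
\end{proof}

\section{Proof of Theorems \ref{1.rigid} and \ref{1.four}}\label{S6}

\paragraph{Results used in the proof.}
Let $g(t)$, $t\in[1,1+\tau]$ with $\tau\leq1$, be a Ricci flow on a closed
manifold with $R\geq-n/2$. Let
$d\nu_x=K_x\,dV=(4\pi\tau)^{-n/2}e^{-f_x}dV$ be the time-$1$ slice of the
conjugate heat kernel based at $(x,1+\tau)$. Its Nash entropy
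$\sN(x)=\int f_x\,d\nu_x-\frac n2$ is continuous in $x$. We use the following
facts.
\begin{enumerate}
\item[(F1)] We have
$\tau\int|\D f_x|^2d\nu_x\leq\frac n2(1+\tau)$,
$\int(f_x-\sN(x)-\frac n2)^2d\nu_x\leq2n$, and
$K_x\leq C\tau^{-n/2}e^{-\sN(x)}$ \cite[Sections 5 and 7]{Ba2}.
\item[(F2)] There is $\eps_n\in(0,\frac12)$ with the following property. If
$\sN\geq-\eps_n$ on all of $M$ and $r=\eps_n\sqrt\tau$, then $|\Rm|\leq r^{-2}$
on $M\times[1+\tau-r^2,1+\tau]$, and all $r$-balls at time $1+\tau$ have volume
at least $c(n)r^n$ \cite[Sections 6 and 10]{Ba2}.
\item[(F3)] For each $\eta>0$ there is $\tau\in(0,\eta)$ such that every
Lipschitz function $\phi$ on $(N,\bar h)$ with $m=\int\phi^2>0$ satisfies
\[
\int\phi^2\log\phi^2-m\log m\leq4\tau\int|\D\phi|^2
-m\Big(\frac n2\log(4\pi\tau)+n-\eta\Big).
\]
This follows from $\mu(\bar h,\tau)\to0$ as $\tau\to0$ \cite[Section 3.1]{Pe1}.
\item[(F4)] If (H) holds, $\Ric(g)\geq-(n-1)g$ and $\Vol(M,g)=|d|\Vol(N,h)$,
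then $\varphi$ is homotopic to a Riemannian covering \cite{BCG2}.
\item[(F5)] A Ricci flow starting sufficiently close in $C^\infty$ to a closed
hyperbolic manifold of dimension at least three is immortal, and its volume
normalization converges smoothly to a metric of constant negative curvature
\cite{Ye}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{1.rigid}]
Suppose the theorem fails. Take a sequence of counterexamples with $N$ and $d$
fixed, $\eps\to0$ and $T\to\infty$. Set $a=\frac13\log T$ and
$b=\frac23\log T$. By \eqref{5.up}, and by Theorem \ref{1.main} applied to the
flows \eqref{5.restart},
\begin{equation}\label{6.V}
V(s)\to V_N\qquad\text{uniformly on }[a,b+1].
\end{equation}
In particular \eqref{4.hyp} holds.

\medskip\noindent\textbf{Step 1: $F$ is almost isometric off a set of small
capacity.}
By \eqref{3.deg} and \eqref{6.V}, the mean of $J$ over $M\times[a',b']$ is at
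least $1-o(1)$. In view of \eqref{5.pt} and \eqref{5.avg}, this forces $J\to1$
and $I\to Q_0$ in the mean. Hence $\EE Q\to Q_0$, and the second part of
Proposition \ref{4.prop} applies. Put $G=[\,|\D^2w+P|^2]$. We can then choose a
time $s_*\in[a',b']$ at which
\[
\int_M\big(|J-1|+|I-Q_0|\big)\,dV\to0,\qquad
\int_M\big(G+|\D f|^2\big)u\,dV\to0 .
\]
At this time, define
\[
\Theta=\big|H-\tfrac1n\mathrm{Id}\big|^2+|F^*\bar h-g|^2+(1-u)^2 .
\]
By Lemma \ref{3.bary}(b) and \eqref{4.u}, $\Theta\to0$ in measure.

Fix a small $\eta\in(0,\frac1{10})$, to be chosen in terms of $n$ in Step 2. On
$\{\Theta\leq\eta^2\}$ we have $H\leq\frac12$ and $u\geq\frac12$. There Lemmas
\ref{3.point} and \ref{3.bary}(c) give
\[
|\D\Theta|^2\leq C\big(1+G+|\D f|^2\big).
\]
Let $\zeta=\zeta_0(\Theta/\eta^2)$, where $\zeta_0$ is smooth with values in
$[0,1]$, equals $1$ on $[0,\frac14]$ and vanishes on $[\frac12,\infty)$. Both
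$1-\zeta$ and $\D\zeta$ are supported in a set whose volume tends to zero, so
\begin{equation}\label{6.cap}
\int_M\big(|\D\zeta|^2+1-\zeta\big)\,dV\to0 .
\end{equation}

\medskip\noindent\textbf{Step 2: an entropy bound.}
Rescale each flow parabolically so that $g(1)=g_{s_*}$, and take $\tau$ from
(F3). Put $e(x)=\int(|\D\zeta|^2+1-\zeta)\,d\nu_x$. We claim that
\begin{equation}\label{6.claim}
e(x)\leq\eta^2\quad\Longrightarrow\quad\sN(x)\geq-C\eta .
\end{equation}

On a neighborhood of the support of $\zeta$, the map $F$ is a local
diffeomorphism and $|F^*\bar h-g|\leq\eta$. In particular $J=1+O(\eta)$ there.
Let $\psi=\zeta\sqrt{K_x}$, and define a Lipschitz function on $N$ by
\[
\phi(z)=\Big(\sum_{F(y)=z}\psi(y)^2\Big)^{1/2}.
\]
The area formula gives $m=\int_N\phi^2=\int J\zeta^2d\nu_x=1+O(\eta)$. Since
$\phi^2$ dominates each summand, it also gives
$\int_N\phi^2\log\phi^2\geq\int_MJ\psi^2\log\psi^2$. By the Cauchy--Schwarz
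inequality and (F1),
\[
4\tau\int_N|\D\phi|^2
\leq(1+C\eta)\,\tau\int_M|2\D\zeta-\zeta\D f_x|^2d\nu_x
\leq\frac n2+C\eta .
\]
We insert these estimates into (F3). The terms containing $\log(4\pi\tau)$
cancel, and $\zeta^2\log\zeta^2\geq-2(1-\zeta)$. What remains is
\[
\int J\zeta^2f_x\,d\nu_x\geq\frac n2-C\eta .
\]
On the other hand, $\|J\zeta^2-1\|_{L^2(\nu_x)}\leq C\eta$. So the variance
bound in (F1) gives
\[
\int J\zeta^2f_x\,d\nu_x
=m\Big(\sN(x)+\frac n2\Big)
+\int(J\zeta^2-1)\Big(f_x-\sN(x)-\frac n2\Big)d\nu_x
\leq m\Big(\sN(x)+\frac n2\Big)+C\eta .
\]
This proves \eqref{6.claim} for small $\eta$. We now fix $\eta$, and with it
$\tau$, so that $C\eta<\eps_n$.

\medskip\noindent\textbf{Step 3: the bound holds everywhere.}
Since $R\geq-n/2$, we have $\int K_x(y)\,dV_{g(1+\tau)}(x)\leq e^{n\tau/2}$ for
every $y$. By \eqref{6.cap} and \eqref{6.V}, the mean of $e$ therefore tends to
zero. So, far out in the sequence, some point satisfies $\sN\geq-\eps_n$.

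Next consider any point $x$ with $\sN(x)\geq-1$. By (F1) we have
$K_x\leq C\tau^{-n/2}$, so \eqref{6.cap} gives $e(x)\to0$, uniformly in such
$x$. By \eqref{6.claim}, far out in the sequence the continuous function $\sN$
takes no values in $[-1,-\eps_n)$. As $M$ is connected, $\sN\geq-\eps_n$
everywhere.

\medskip\noindent\textbf{Step 4: conclusion.}
By (F2) and \eqref{6.V}, the curvature, injectivity radius and diameter are
uniformly controlled on a fixed time interval ending at $1+\tau$. By Hamilton's
compactness theorem \cite{Ha2}, a subsequence converges smoothly, up to
diffeomorphisms, to a Ricci flow on a closed manifold.

The limit satisfies $R\geq-\frac n{2t}$ and $t^{-n/2}\Vol\equiv V_N$. Hence
$R\equiv-\frac n{2t}$, and the evolution equation of $R$ gives
$\Ric=-\frac1{2t}g$. Far out in the sequence, $M$ is diffeomorphic to the limit
manifold. So (F4) shows that the limit has constant negative curvature and that
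$\varphi$ is homotopic to a covering.

By (F5), our flows are then immortal and converge after volume normalization.
Since $0<V_\infty<\infty$, the metrics $g(t)/t$ converge as well. This
contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{1.four}]
By assumption, $\sigma$ is bounded. From \eqref{3.resc} we have
$\int_0^\infty\!\int\sigma\,dV\,ds\leq V(0)$ and
\[
\frac d{ds}\int_M\sigma\,dV=\int_M\big(2|\sT|^2-\sigma-\sigma^2\big)\,dV .
\]
Hence $\int_0^\infty\!\int|\sT|^2dV\,ds<\infty$, and
$\int|\Ric+\frac12g|^2dV\to0$ along some sequence $s\to\infty$. Along this
sequence we pass to the limit in
\[
2\chi(M)\pm3\sign(M)=\frac1{4\pi^2}\int_M\Big(2|W^\pm|^2+\frac{R^2}{24}
-\frac12\Big|\Ric-\frac R4g\Big|^2\Big)dV,
\]
as in \cite{FZZ}. This gives
\begin{equation}\label{6.GB}
2\chi(M)-3|\sign(M)|\geq\frac{V_\infty}{24\pi^2}.
\end{equation}

Gromov's smoothing inequality \cite[Section 2.4]{Gr} states that
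\[
\|M\|\leq n!\int_M\sup_{|v|=1}\|\partial_vp_x\|^n\,dV
\]
for every smooth equivariant family $p_x$ of probability measures on $\tM$,
where the norm on the right is the total variation. Take
$p_x=\sum_\gamma k_\gamma(x)\delta_{\gamma^{-1}x_0}$ for a fixed $x_0\in\tM$.
By Lemma \ref{3.point},
$\|\partial_vp_x\|\leq\sI(v,v)^{1/2}\leq2^{-1/2}$. For $n=4$ this yields
$\|M\|\leq6V_\infty$, and the first inequality of the theorem follows from
\eqref{6.GB}.

Now assume (H). The Gauss--Bonnet formula for $N$ gives
$V_N=48\pi^2|d|\chi(N)$, and Corollary \ref{1.cor} gives $V_\infty\geq V_N$.
With \eqref{6.GB}, this proves the second inequality. If it is an equality,
then $V_\infty=V_N$. So Theorem \ref{1.rigid} applies to the flow
\eqref{5.restart} for large $t$.

Finally, let $\varphi$ be a homotopy equivalence. Then $|d|=1$,
$\chi(M)=\chi(N)$ and $|\sign(M)|=|\sign(N)|=0$. Thus equality holds, and
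$\varphi$ is homotopic to a one-sheeted covering, that is, to a diffeomorphism.
\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{BK} F.~Balacheff and S.~Karam, Macroscopic Schoen conjecture for
manifolds with nonzero simplicial volume, \emph{Trans. Amer. Math. Soc.}
\textbf{372} (2019).
\bibitem{Ba1} R.~Bamler, Long-time behavior of 3-dimensional Ricci flow:
introduction, \emph{Geom. Topol.} \textbf{22} (2018).
\bibitem{Ba2} R.~Bamler, Entropy and heat kernel bounds on a Ricci flow
background, arXiv:2008.07093.
\bibitem{Ba3} R.~Bamler, Structure theory of non-collapsed limits of Ricci
flows, arXiv:2009.03243.
\bibitem{BCG1} G.~Besson, G.~Courtois and S.~Gallot, Volume et entropie
minimale des espaces localement sym\'etriques, \emph{Invent. Math.}
\textbf{103} (1991).
\bibitem{BCG2} G.~Besson, G.~Courtois and S.~Gallot, Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative,
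\emph{Geom. Funct. Anal.} \textbf{5} (1995).
\bibitem{FZZ} F.~Fang, Y.~Zhang and Z.~Zhang, Non-singular solutions to the
normalized Ricci flow equation, \emph{Math. Ann.} \textbf{340} (2008).
\bibitem{FIN} M.~Feldman, T.~Ilmanen and L.~Ni, Entropy and reduced distance
for Ricci expanders, \emph{J. Geom. Anal.} \textbf{15} (2005).
\bibitem{FH} M.~Flaim and E.~Hupp, On a parabolic curvature lower bound
generalizing Ricci flows, arXiv:2507.05032.
\bibitem{Gr} M.~Gromov, Volume and bounded cohomology,
\emph{Publ. Math. IH\'ES} \textbf{56} (1982).
\bibitem{Gu} L.~Guth, Volumes of balls in large Riemannian manifolds,
\emph{Ann. of Math.} \textbf{173} (2011).
\bibitem{Ha1} R.~Hamilton, A matrix Harnack estimate for the heat equation,
\emph{Comm. Anal. Geom.} \textbf{1} (1993).
\bibitem{Ha2} R.~Hamilton, A compactness property for solutions of the Ricci
flow, \emph{Amer. J. Math.} \textbf{117} (1995).
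\bibitem{HN} H.-J.~Hein and A.~Naber, New logarithmic Sobolev inequalities and
an $\eps$-regularity theorem for the Ricci flow,
\emph{Comm. Pure Appl. Math.} \textbf{67} (2014).
\bibitem{Hu} S.~Huang, On the long-time behavior of immortal Ricci flows,
arXiv:1908.05410.
\bibitem{KSX} D.~Kazaras, A.~Song and K.~Xu, Scalar curvature and volume
entropy of hyperbolic 3-manifolds, arXiv preprint (2023).
\bibitem{KL} B.~Kleiner and J.~Lott, Notes on Perelman's papers,
\emph{Geom. Topol.} \textbf{12} (2008).
\bibitem{LeW} F.~Ledrappier and X.~Wang, An integral formula for the volume
entropy with applications to rigidity, \emph{J. Differential Geom.}
\textbf{85} (2010).
\bibitem{LiW} P.~Li and J.~Wang, Complete manifolds with positive spectrum, II,
\emph{J. Differential Geom.} \textbf{62} (2002).
\bibitem{Lo} J.~Lott, Dimensional reduction and the long-time behavior of Ricci
flow, \emph{Comment. Math. Helv.} \textbf{85} (2010).
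\bibitem{Mu} R.~M\"uller, Monotone volume formulas for geometric flows,
\emph{J. reine angew. Math.} \textbf{643} (2010), 39--57.
\bibitem{Pe1} G.~Perelman, The entropy formula for the Ricci flow and its
geometric applications, arXiv:math/0211159.
\bibitem{Pe2} G.~Perelman, Ricci flow with surgery on three-manifolds,
arXiv:math/0303109.
\bibitem{Sc} R.~Schoen, Variational theory for the total scalar curvature
functional for Riemannian metrics and related topics,
\emph{Lecture Notes in Math.} \textbf{1365}, Springer (1989).
\bibitem{Ya} S.-T.~Yau, Harmonic functions on complete Riemannian manifolds,
\emph{Comm. Pure Appl. Math.} \textbf{28} (1975).
\bibitem{Ye} R.~Ye, Ricci flow, Einstein metrics and space forms,
\emph{Trans. Amer. Math. Soc.} \textbf{338} (1993).
\bibitem{Zh} Q.~S.~Zhang, Some gradient estimates for the heat equation on
domains and for an equation by Perelman, \emph{Int. Math. Res. Not.} (2006).
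\end{thebibliography}}
\end{document}
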